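\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{introfactor}{Theorem \ref{factor}}
\newtheorem*{intronull}{Theorem \ref{null}}
\newtheorem*{introvk}{Corollary \ref{vk}}
\newtheorem*{introvone}{Theorem \ref{vone}}
\newtheorem*{introsec}{Theorem \ref{secondary}}
\newtheorem*{introeq}{Theorem \ref{equivariant}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\St}{St}

\title[The Cohen--Moore--Neisendorfer theorem at all heights]
{The Cohen--Moore--Neisendorfer theorem\\ at all chromatic heights}
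\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The iterated suspension fibers of an odd sphere are the spaces
$F_m(S^{2n-1})$, $m\geq1$, constructed by Weiss~\cite{W} and studied by
Arone~\cite{A1}. The first is the sphere itself, and the others lie in
fibration sequences
\[
F_{m+1}(S^{2n-1})\to F_m(S^{2n-1})\xrightarrow{\sigma_m}
\Omega^{2m}F_m(S^{2n+1}).
\]
The map $\sigma_1$ is the double suspension, and its fiber $F_2(S^{2n-1})$ is
usually written~$W_n$. Localize at a prime $p\geq5$. Cohen, Moore and
Neisendorfer (\cite{CMN1}, \cite{CMN2}) proved that $p$ annihilates
$\pi_*(W_n)$ and that $\sigma_1$ divides~$p$: there is a map
$\pi\colon\Omega^2S^{2n+1}\to S^{2n-1}$ whose composition with $\sigma_1$, in
either order, is the $p^{\text{th}}$ power map. We show that $\sigma_{p^k}$
divides $v_k$ for every~$k$, and that a single map $\pi$ induces all of the
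complementary factors.

Gray~\cite{G2} proposed that the theorem of Cohen, Moore and Neisendorfer is
the beginning of a hierarchy of unstable EHP sequences, whose first
differentials correspond to multiplication by $p,v_1,v_2,\dots$. The Anick
spaces (\cite{An}, \cite{GT}) supply the stage which follows the spheres, and
their universal properties were investigated in \cite{G3} and \cite{G4} for the
sake of this program. The known results on the higher suspension maps concern
periodic homotopy groups. The secondary suspension
$W_n\to\Omega^{2p}W_{n+1}$ of~\cite{C} is a $v_1$-periodic equivalence
(\cite{M}, \cite{Th}; see also \cite{MT}), and $F_m(S^{2n-1})$ has no
$v_k$-periodic homotopy when $m>p^k$ (\cite{A1}). These results rest on
vanishing lines in Adams spectral sequences. They show that each homotopy class
is killed by some power of~$v_k$, with a bound which grows with the dimension
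of the class.

Since the Smith--Toda complexes need not exist, we have to say what
multiplication by $v_k$ means. Let $G=\Z/p$ act on $L=\C$ by $p^{\text{th}}$
roots of unity, and let $\lambda\colon S^L\to S^L/G=S^2$ be the map
$z\mapsto z^p$. The Thom space of $L$ over the $(2m-2)$-skeleton of $BG$ is a
stunted lens space $B_m$ with cells in dimensions $2,3,\dots,2m$, and $\lambda$
induces a map
\[
t_m\colon B_m\to S^2 .
\]
In a complex oriented cohomology theory, $t_m$ induces multiplication by the
series $[p](x)/x$. Thus it carries $p$ on the bottom cell and, modulo the
earlier generators, $v_k$ on the cell of dimension~$2p^k$. Let
$c\colon B_m\to S^{2m}$ be the pinch map. We prove:

\begin{introfactor}
For all $m\geq1$ and $n\geq2$ there is a map
$\pi\colon\Omega^2F_m(S^{2n+1})\to F_m(S^{2n-1})$, commuting with $\sigma_m$ up
to homotopy, and a homotopy commutative diagram
\[
\xymatrix@C=40pt{
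\Omega^2F_m(S^{2n-1})\ar[r]^-{\Omega^2\sigma_m}\ar[d]_{t_m^*}
&\Omega^{2m+2}F_m(S^{2n+1})\ar[d]^{\Omega^{2m}\pi}\\
\Map(B_m,F_m(S^{2n-1}))&\Omega^{2m}F_m(S^{2n-1}).\ar[l]_-{c^*}
}
\]
\end{introfactor}

When $m=1$ this is the equation $\pi\sigma_1=p$. When $m=p^k$ it is the
equation $\pi\sigma_{p^k}=v_k$. The corresponding exponent theorem is:

\begin{intronull}
If $l>m$ and $n\geq2$, the map
\[
t_m^*\colon\Omega^2F_l(S^{2n-1})\to\Map(B_m,F_l(S^{2n-1}))
\]
is null homotopic.
\end{intronull}

In this sense the first powers of $p,v_1,\dots,v_k$ all vanish on
$F_l(S^{2n-1})$ for $l>p^k$. For arbitrary periodic self maps we obtain:

\begin{introvk}
Let $v\colon\Sigma^dK\to K$ be a $v_k$ self map of a finite complex, $k\geq1$.
There are integers $a$ and $r$, depending only on~$v$, such that $v^r$ induces
a null homotopic map
\[
\Map(\Sigma^aK,F_l(S^{2n-1}))\to\Map(\Sigma^{a+rd}K,F_l(S^{2n-1}))
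\]
for all $l>p^k$ and all $n\geq2$.
\end{introvk}

In section~\ref{sec6} we translate the case $k=1$ into classical terms.

\begin{introvone}
Let $F=F_l(S^{2n-1})$ with $l>p$ and $n\geq2$. The restriction to the bottom
cell $\Map(\Sigma^{4p}V(1),F)\to\Omega^{4p}F$ has a right homotopy inverse, and
$v_1^2$ annihilates $\pi_*(F;\Z/p)$.
\end{introvone}

\begin{introsec}
For $n\geq2$ there is a map $\sigma\colon W_n\to\Omega^{2p}W_{n+1}$, inducing
an isomorphism in $\pi_{2np-3}$, such that for every $x\in\pi_*(W_n)$ the class
$\pi_*\sigma_*(x)$ lies in the Toda bracket $\{x,p,\alpha_1\}$, up to a fixed
unit.
\end{introsec}

All of these follow from an equivariant form of the theorem of Cohen, Moore and
Neisendorfer.

\begin{introeq}
For $n\geq2$ there is a $G$-map
$\psi\colon\Omega^2(S^L\wedge S^{2n-1})\to S^{2n-1}$ such that the composition
\[
\Omega^2S^{2n-1}\to\Omega^L\Omega^2(S^L\wedge S^{2n-1})
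\xrightarrow{\Omega^L\psi}\Omega^LS^{2n-1}
\]
is $G$-homotopic to $\lambda^*$. If we write $S^{2n-1}=S^V\wedge S^3$, the map
and the homotopy are natural in the Hermitian space $V$ and compatible with
suspension.
\end{introeq}

The proof occupies sections~\ref{sec1} through~\ref{sec4} and does not use the
nonequivariant theorem. From \cite{CMN1} we take the idea of passing through
the fiber of the pinch map on a Moore space, and from \cite{GT} the idea of
playing the mod~$p$ sphericity of its homology against a target of
exponent~$p$. Our targets are the layers of the Goodwillie tower of the sphere.
The requirement of naturality in $V$ confines the obstructions to a range of
dimensions in which, by \cite{AM} and \cite{A1}, these layers are
Eilenberg--MacLane spectra. The possibility of approaching the nonequivariant
theorem through the calculus of functors is raised by Nervo~\cite{N}.

Throughout, $p\geq5$ and $q=2p-2$. Spaces, maps and mapping spaces are pointed,
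and cohomology is reduced with $\Z/p$ coefficients. Spectra and the targets of
our maps are localized at~$p$. We write $Y^r$ for the $r$-fold smash power
of~$Y$. An object is $b$-connective if its homotopy groups vanish below
dimension~$b$.

\section{}\label{sec1}

We begin by making precise the naturality that we need. The constructions are
those of Weiss~\cite{W}, in their complex form.

\begin{definition}
A family $Y$ is a unitary prespectrum. That is, it consists of a space $Y(V)$
for each finite dimensional Hermitian space $V$, continuously functorial for
isometric isomorphisms, together with natural, unital and associative maps
$S^U\wedge Y(V)\to Y(U\oplus V)$. A stable family is defined in the same way,
with spectra in place of spaces. A map of families is an equivalence if it is a
weak equivalence at every~$V$.
\end{definition}

We do not invert stable equivalences of prespectra. Mapping spaces, limits and
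colimits of families are taken in the derived sense. Any homotopy functor which
preserves the one point space can be applied to a family, one $V$ at a time.
This is the meaning of $\Omega Y$, $\Sigma^\infty Y$, $Y\wedge Y'$ and the
James construction~$J(Y)$. Put $\sh_UY(V)=Y(U\oplus V)$ and $\sh=\sh_\C$. The
structure maps give a map of families
\[
e\colon S^U\wedge Y\to\sh_UY
\]
which is equivariant for the unitary group of~$U$.

Let $T$ be the family $T(V)=S^V$, and define a family $Y^{[k]}$ by
\[
Y^{[k]}(U)=\Map(T^k,\sh_UY).
\]
For stable families we use the mapping spectrum. Then $Y^{[1]}=Y$, and
$[T^k\wedge Q,Y]=[Q,Y^{[k]}(0)]$ for each complex~$Q$. The construction
commutes with homotopy limits and with~$\sh_U$, and it carries the adjoint
$Y\to\Omega^U\sh_UY$ of $e$ to the corresponding map for~$Y^{[k]}$. Since
$\sh_UT^k=S^{kU}\wedge T^k$, applying $\sh_U$ to maps defines an equivariant
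map of families
\begin{equation}\label{sigmaU}
S^{kU}\wedge Y^{[k]}\to\sh_UY^{[k]}
\end{equation}
whose restriction to the diagonal $S^U\subset S^{kU}$ is~$e$. We choose
coordinates in $\C^k$ in which the diagonal is the first axis. Let $\sigma_k$
be the adjoint of \eqref{sigmaU} for $U=\C$. Mapping the cofibrations
$S(V)_+\wedge S^{kV}\to S^{kV}\to S^{(k+1)V}$ into the shifts of $Y$ gives
Weiss's fibration sequence (\cite[\S\S1--2]{W})
\begin{equation}\label{weiss}
Y^{[k+1]}\to Y^{[k]}\xrightarrow{\sigma_k}\Omega^{2k}\sh Y^{[k]}.
\end{equation}
We reserve the letter $S$ for the family $T\wedge S^3$, localized at~$p$. The
spaces of the introduction are
\[
F_m(S^{2n-1})=S^{[m]}(\C^{n-2}).
\]

\begin{lemma}\label{conn}
Let $Z$ be a stable family such that $Z(V)$ is $(2m\dim V+b)$-connective for
all~$V$. Then the same is true of $Z^{[k]}$ for $k\leq m$, and it is true of
the cofiber of $Z^{[m]}\to Z$ with $b+2$ in place of~$b$.
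\end{lemma}

\begin{proof}
If $k<m$ and $Z^{[k]}$ satisfies the estimate, then $\Omega^{2k}\sh Z^{[k]}$
satisfies it with $b+2$ in place of~$b$. Both statements follow from
\eqref{weiss} by induction on~$k$.
\end{proof}

Call a stable family $N$ \emph{$m$-negligible} if there is an integer $b$ such
that $N(V)$ is $(2(m+1)\dim V+b)$-connective for all~$V$. Say that a stable
family $D$ has \emph{degree at most~$m$} if $D^{[m+1]}\simeq*$.

\begin{lemma}\label{negl}
If $N$ is $m$-negligible and $D$ has degree at most~$m$, then $[N,D]=0$.
\end{lemma}

\begin{proof}
Let $\tau Z$ be the cofiber of $Z^{[m+1]}\to Z$. The natural map
$Z\to\tau Z$ is an equivalence for $Z=D$. Hence any map $N\to D$ factors
through the colimit of $N\to\tau N\to\tau^2N\to\cdots$. This colimit is
contractible by~\ref{conn}.
\end{proof}

We will apply this to suspension spectra of loop spaces. Recall from \cite{A2}
and \cite{AK} that there is a natural tower
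\begin{equation}\label{cobar}
\Sigma^\infty\Omega Y\to\dots\to Q_r(Y)\to Q_{r-1}(Y)\to\dots\to Q_0(Y)=*
\end{equation}
whose $r^{\text{th}}$ layer is $\Sigma^{-r}\Sigma^\infty Y^r$. If $Y$ is
$s$-connected with $s\geq1$, the fiber of $\Sigma^\infty\Omega Y\to Q_r(Y)$ is
$(r+1)s$-connective. If $Y=\Sigma K$ with $K$ connected, the James splitting
splits the tower, naturally in~$K$.

\begin{definition}
A family $Y$ has cells bounded by the function $b(k)$ if, for every~$m$,
$\Sigma^\infty Y$ is a finite iterated extension of $m$-negligible families and
of families $\Sigma^d\Sigma^\infty T^k$ with $1\leq k\leq m$ and $d\leq b(k)$.
\end{definition}

\begin{lemma}\label{cells}
\textup{(a)} Suppose that $Y$ has cells bounded by $b(k)$, that $D$ has degree
at most~$m$, and that $D^{[k]}(0)$ is $(b(k)+1)$-connective for $k\leq m$. Then
$[\Sigma^\infty Y,D]=0$.

\textup{(b)} For $0\leq i<a$, the family $\Omega^iJ(T\wedge S^a)$ has cells
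bounded by $ak-i$.
\end{lemma}

\begin{proof}
Part (a) follows from~\ref{negl}. For $i=0$, part (b) follows from the James
filtration. For $i>0$, apply \eqref{cobar} to
$Y=\Omega^{i-1}J(T\wedge S^a)$. The fiber of
$\Sigma^\infty\Omega Y\to Q_m(Y)$ is $m$-negligible. By induction the
$r^{\text{th}}$ layer is built from $m$-negligible families and from cells
$\Sigma^d\Sigma^\infty T^k$ with $d\leq ak-r(i-1)-r\leq ak-i$.
\end{proof}

\section{}\label{sec2}

Here we describe the obstruction groups for maps of families into~$S$. Write
$P_m(Y)$ for the Goodwillie tower of the identity functor and $D_m(Y)$ for the
spectrum of its $m^{\text{th}}$ layer~(\cite{Go}). The tower converges for
simply connected~$Y$, we have $P_1(Y)=\Omega^\infty\Sigma^\infty Y$, and there
are natural fibration sequences
\[
P_m(Y)\to P_{m-1}(Y)\to\Omega^\infty\Sigma D_m(Y),\qquad
D_m(Y)=(\partial_m\wedge Y^m)_{h\Sigma_m}.
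\]
Let $\mathcal A_{j-1}$ be the subalgebra of the Steenrod algebra generated by
$\beta$ and the $\mathcal P^{p^i}$ with $i\leq j-2$. We use the following
results of Arone and Mahowald (\cite[3.13, 3.16, 3.17 and \S4]{AM}) and, for
the last part, of Arone and Dwyer~(\cite{AD}). They are collected in
\cite[\S1.2]{N}.

\begin{Theorem}\label{AM}
\textup{(a)} $D_m(S^{2n-1})\simeq*$ unless $m$ is a power of~$p$.

\textup{(b)} If $m=p^j$ with $j\geq1$, then $D_m(S^{2n-1})$ is
$(2nm-2j-1)$-connective and its cohomology is free over~$\mathcal A_{j-1}$.

\textup{(c)} $D_m(S^{2n})\simeq*$ unless $m$ is $p^j$ or $2p^j$ for some~$j$.
For $m=p^j$ the suspension $D_m(S^{2n-1})\to\Sigma^{-1}D_m(S^{2n})$ is an
equivalence.

\textup{(d)} Let $m=p^j$ and let $H=(\Z/p)^j\subset\Sigma_m$ act by
translation. There is a comparison, natural in~$Y$, of $D_m(Y)$ with the
Steinberg summand of $\Sigma^{-j}\Sigma^\infty(Y^m)_{hH}$. It is an equivalence
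when $Y$ is an odd sphere.
\end{Theorem}

Abbreviate the stable family $D_m(S)$ to~$D_m$. The freeness argument in the
next proof is essentially that of~\cite{A1}.

\begin{proposition}\label{gem}
\textup{(a)} $D_m$ and $D_m(\Sigma S)$ have degree at most~$m$.

\textup{(b)} Let $m=p^j$ with $j\geq1$, and let $k\leq m$. Then $D_m^{[k]}(0)$
is $(4m-2j-1)$-connective, and its Postnikov section through dimension $4m-2$
is a product of suspensions of~$H\Z/p$.
\end{proposition}

\begin{proof}
Let $\rho\subset\C^m$ be the orthogonal complement of the diagonal and let
$\St_{k-1}$ be the manifold of orthonormal $(k-1)$-frames in~$\rho$. A frame
defines an embedding $\C^k\to\C^m$ which preserves the diagonal, and hence a
map $T^k\to T^m$. For a spectrum $C$ we obtain a map
\[
(\St_{k-1})_+\wedge C\wedge T^m\to(C\wedge T^m)^{[k]}.
\]
On the left side, $\sigma_k$ is induced by the zero section of the complementary
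bundle $\gamma$ over~$\St_{k-1}$. This bundle has rank $m-k$ and its sphere
bundle is~$\St_k$. By \eqref{weiss} and induction on~$k$, the map is an
equivalence (compare \cite[5.7]{W}). By \eqref{weiss} again, $(-)^{[k]}$
commutes with homotopy orbits of stable families. Since $\St_m$ is empty, this
proves~(a).

The connectivity in (b) follows from \ref{AM}(b) and~\ref{conn}. Next put
$R_k=H^*(((\St_{k-1})_+)_{hH})$. For the family $\Sigma^\infty(S^m)_{hH}$, where
$S^m$ is the smash power of the family~$S$, the Thom isomorphism identifies
$\sigma_k^*$ with multiplication on $R_k$ by the Euler class of~$\gamma$. This
is the Chern class $c_{m-k}$ of the representation $\rho$ of~$H$. The nonzero
classes among $c_{m-1},\dots,c_1$ are, up to sign, the $j$ Dickson invariants,
and these form a regular sequence in $R_1=H^*(BH_+)$.

We claim that $R_k$ is free over $R_1/(c_{m-1},\dots,c_{m-k+1})$. Assume this
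for some $k<m$. If $c_{m-k}=0$ in~$R_1$, the Gysin sequence shows that
$R_{k+1}$ is free of rank two over~$R_k$. Otherwise $c_{m-k}$ acts injectively
on $R_k$ and $R_{k+1}=R_k/(c_{m-k})$. This proves the claim, and shows that
$\sigma_k^*$ is either zero or a monomorphism.

By \ref{AM}(d), $D_m$ is a retract of a desuspension of this family. So
$\sigma_k^*$ is zero or a monomorphism for $D_m$ as well, and \eqref{weiss}
gives short exact sequences in cohomology. Now $\mathcal A_{j-1}$ is a finite
connected Hopf algebra. If two terms of a short exact sequence of modules over
it are free, so is the third. By \ref{AM}(b) and induction,
$H^*(D_m^{[k]}(V))$ is free over $\mathcal A_{j-1}$ for all $k$ and~$V$.

Put $b=4m-2j-1$. A basis defines a map from $D_m^{[k]}(0)$ to a product of
suspensions of~$H\Z/p$. Since $\mathcal A_{j-1}$ agrees with the Steenrod
algebra below degree $qp^{j-1}$, this map is an isomorphism in cohomology below
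dimension $b+qp^{j-1}$. The spectra have finite type, so it is an isomorphism
in homotopy through dimension $b+qp^{j-1}-2\geq4m-2$.
\end{proof}

\section{}\label{sec3}

We now construct the source of the obstruction problem. In this section an
equivalence of $G$-spaces is required to be an equivalence on fixed points as
well. We write $Y/G$ for the homotopy pushout of
\[
Y^G\leftarrow(Y^G)_{hG}\to Y_{hG}.
\]
For a $G$-CW complex this is the ordinary orbit space. Borel cohomology is
written~$H_G^*$.

Let $P$ be the mapping cone of $1\wedge\lambda\colon S^1\wedge S^L\to S^3$.
This is a four dimensional mod~$p$ Moore space with an action of~$G$. Let
$g\colon P\to A=S^2\wedge S^L$ be the pinch map and let $X=A\cup_gCP$. Then $X$
is equivalent to $S^4$ with trivial action, and the inclusion $A\subset X$ has
degree~$\pm p$. On fixed points, $g$ is the projection $S^3\vee S^2\to S^2$.

\begin{lemma}\label{orbit}
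For $s\geq0$ and $d\geq3s+2$, the map $g$ induces a monomorphism
$H^d(A^s/G)\to H^d(P^s/G)$.
\end{lemma}

\begin{proof}
The fixed sets have dimension at most~$3s$. We may therefore replace the two
groups by $H^d_G(A^s,(A^s)^G)$ and $H^d_G(P^s,(P^s)^G)$. Let $C$ be the mapping
cone of $P^s\to A^s$. It is enough to show that
\begin{equation}\label{rel}
H_G^*(C,C^G)\to H_G^*(A^s,(A^s)^G)
\end{equation}
is zero.

The map $H^*_G(P)\to H^*(P)$ is onto. Indeed, the top class comes from the Thom
class of~$A$, and the generator of $H^3_G(S^3)$ extends over $P$ because its
coboundary in $H^4_G(A)\cong H^4(A)$ is a multiple of~$p$. Taking products,
$H^*_G(P^s)\to H^*(P^s)$ is onto. The coboundary $H^*(P^s)\to H^{*+1}(C)$ is
also onto, since $H^*(A^s)\to H^*(P^s)$ is a monomorphism. Hence
$H^*_G(C)\to H^*(C)$ is onto, and by the Leray--Hirsch theorem $H^*_G(C)$ is
free over $H^*(BG_+)$.

The group $H^*_G(C,C^G)=H^*(C/G,C^G)$ is finite, so its image in this free
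module is zero. Every class in it is therefore a coboundary from $H^*_G(C^G)$.
But $(P^s)^G\to(A^s)^G$ has a right homotopy inverse, so $(A^s)^G\to C^G$ is
null homotopic. It follows that \eqref{rel} is zero.
\end{proof}

For a pair $(Y,B)$, let $J(Y,B)\subset J(Y)$ consist of the words in which every
letter after the first lies in~$B$. This is Gray's model for the fiber of the
pinch map $Y\cup CB\to\Sigma B$ (\cite{G1}). It is filtered by word length, with
quotients $Y\wedge B^{k-1}$. Define two families of $G$-spaces
\[
E=J(T\wedge X,T\wedge A),\qquad
E'=\bigvee_{k\geq1}T^k\wedge X\wedge P^{k-1},
\]
and filter $E'$ by its partial wedges.

\begin{lemma}\label{spherical}
There is a filtered $G$-map $E'\to E$ which induces
\[
1\wedge g^{k-1}\colon T^k\wedge X\wedge P^{k-1}\to T^k\wedge X\wedge A^{k-1}
\]
on the $k^{\text{th}}$ quotient.
\end{lemma}

\begin{proof}
We omit the factor $T$ from the notation. The definition of $X$ gives a map of
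pairs $(X\vee CP,P)\to(X,A)$ which is the identity on $X$ and is $g$ on~$P$.
Consider the filtered maps
\[
X\wedge J(P)_+\leftarrow J(X\vee CP,P)\to J(X,A),
\]
where the first collapses the words which begin in~$CP$. It is an equivalence
on each filtration quotient, and so is a filtered equivalence. Since
$X\simeq S^4$, the James splitting gives a filtered equivalence
$X\wedge J(P)_+\simeq\bigvee X\wedge P^{k-1}$. All of these maps are natural.
Hence they are $G$-maps of families, and the same argument applies to the fixed
points, because $P^G$ is connected.
\end{proof}

\section{}\label{sec4}

The two preceding sections combine to give the equivariant theorem. We first
show that the obstructions on $\Omega E/G$ are detected on $\Omega E'/G$.

\begin{lemma}\label{detect}
For $m=p^j$ with $j\geq1$, the map
\[
[\Sigma^\infty(\Omega E/G),\Sigma D_m]\to
[\Sigma^\infty(\Omega E'/G),\Sigma D_m]
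\]
is a monomorphism.
\end{lemma}

\begin{proof}
Call a map of stable families good if it induces a monomorphism on
$[-,\Sigma D_m]$. Suppose given a map of cofibration sequences
\[
\xymatrix@R=16pt{
K'\ar[r]\ar[d]&K\ar[r]\ar[d]&K''\ar[d]\\
Z'\ar[r]&Z\ar[r]&Z''
}
\]
in which the top row splits and the outer maps are good. Then the middle map is
good. For a class on $Z$ which vanishes on $K$ must vanish on~$Z'$, so it comes
from a class on~$Z''$. By the splitting this class vanishes on~$K''$, and so it
is zero.

Apply the tower \eqref{cobar} to $E'\to E$ and to the map of fixed points, and
form the homotopy pushouts which define the orbit spaces. This gives towers
under $\Sigma^\infty(\Omega E'/G)$ and $\Sigma^\infty(\Omega E/G)$. The values
at $V$ of $E$, $E'$ and their fixed points are $(2\dim V+3)$-connected. So
by~\ref{negl} we may pass to the $m^{\text{th}}$ stages. The tower for $E'$
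splits, because $E'$ is a suspension. It is therefore enough to show that the
maps of layers
\[
\Sigma^{-r}\Sigma^\infty((E')^r/G)\to\Sigma^{-r}\Sigma^\infty(E^r/G),
\qquad1\leq r\leq m,
\]
are good. Filter both sides by total word length. The quotients by the
$m^{\text{th}}$ filtration are $m$-negligible, and the filtration on the left
splits. By~\ref{spherical} we are reduced to the maps
\[
T^k\wedge\Sigma^{3r}(P^{k-r}/G)\to T^k\wedge\Sigma^{3r}(A^{k-r}/G),
\qquad1\leq r\leq k\leq m,
\]
which are the identity on~$T^k$.

Both sides have the form $T^k\wedge Q$ with $\dim Q\leq4k-r\leq4m-1$. For such
complexes \ref{gem}(b) gives a natural isomorphism
\[
[\Sigma^\infty T^k\wedge Q,\Sigma D_m]\cong
\prod_{d=4m-2j}^{4m-1}H^d(Q)\otimes\pi_{d-1}\bigl(D_m^{[k]}(0)\bigr).
\]
Since $p\geq5$, we have $m\geq2j+2$, and so
\begin{equation}\label{range}
4m-2j\geq3m+2 .
\end{equation}
Thus $d-3r\geq3(k-r)+2$ in each factor, and \ref{orbit} applies.
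\end{proof}

The inclusion of $E$ in $J(T\wedge X)\simeq\Omega\Sigma^2S$, on which $G$ acts
trivially, gives a map
\[
f_1\colon\Omega E/G\to\Omega^2\Sigma^2S\to\Omega^\infty\Sigma^\infty S=P_1(S).
\]

\begin{proposition}\label{lift}
The map $f_1$ lifts to a map of families $f\colon\Omega E/G\to S$.
\end{proposition}

\begin{proof}
Since the Goodwillie tower converges, it suffices to show that every map
$\Omega E/G\to P_{m-1}(S)$ lifts to $P_m(S)$, for $m\geq2$. By \ref{AM}(a) we
may assume that $m=p^j$. By~\ref{detect} we need only show that the obstruction
vanishes on $\Omega E'/G$. The suspension induces a map of towers
$P_*(S)\to\Omega P_*(\Sigma S)$, which is an equivalence on the
$m^{\text{th}}$ layer by \ref{AM}(c). So we must show that the adjoint
composition
\[
\Sigma(\Omega E'/G)\to P_{m-1}(\Sigma S)\to\Omega^\infty\Sigma D_m(\Sigma S)
\]
is null homotopic.

Now $E'$ is the suspension of $\bigvee T^k\wedge S^3\wedge P^{k-1}$. By the
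James splitting, $\Sigma(\Omega E'/G)$ is a wedge of families
$\Sigma T^k\wedge Q$ with $\dim Q\leq4k-1$. We treat each summand separately.
If $k\leq2m/p$, the composition lies in $[Q,\Sigma D_m^{[k]}(0)]$. This group
is zero by \ref{gem}(b), since $4k-1<3m+2\leq4m-2j$. Suppose that $k>2m/p$. By
\ref{AM}(c) and \ref{gem}(a), every layer of $P_{m-1}(\Sigma S)$ has degree at
most $2m/p$. Hence $P_{m-1}(\Sigma S)^{[k]}\simeq*$, and the first map in the
composition is already null homotopic on this summand.
\end{proof}

From now on fixed points play no further role in the statements. A $G$-map or
$G$-homotopy means a homotopy coherent one, that is, one of fibrations
over~$BG$.

\begin{definition}\label{cmn}
A CMN map for a family $Y$ is a $G$-map $\psi\colon\Omega^2\sh_LY\to Y$, where
$G$ acts trivially on~$Y$, such that the composition
\[
\Omega^2Y\xrightarrow{e}\Omega^L\Omega^2\sh_LY
\xrightarrow{\Omega^L\psi}\Omega^LY
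\]
is $G$-homotopic to~$\lambda^*$. We write $\pi\colon\Omega^2\sh Y\to Y$ for the
underlying map of~$\psi$.
\end{definition}

\begin{Theorem}\label{equivariant}
The family $S$ has a CMN map.
\end{Theorem}

\begin{proof}
We have $\sh_LS=\Sigma(T\wedge A)$, and $A^G$ is connected. Let $\psi$ be the
composition
\[
\Omega^2\sh_LS\simeq\Omega J(T\wedge A)\to\Omega E\to\Omega E/G
\xrightarrow{f}S .
\]
The $G$-map $\psi e\colon S^L\wedge\Omega^2S\to S$ factors through the orbit
space of its source. That is, it has the form
\[
S^L\wedge\Omega^2S\xrightarrow{\lambda\wedge1}\Sigma^2\Omega^2S
\xrightarrow{\theta}S .
\]
We must arrange that $\theta$ is homotopic to the evaluation map. On the bottom
cell $\psi e$ has degree $\pm p$, the degree of $A\subset X$. Since $\lambda$
has degree~$p$, the map $\theta$ has degree~$\pm1$. Composing $\psi$ with a
reflection of $S^3$ if necessary, we may assume that this degree is~$1$.

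The inclusion of the bottom cell $S\to\Sigma^2\Omega^2S$ has a stably
$1$-negligible cofiber. By~\ref{negl}, a map $\Sigma^2\Omega^2S\to P_1(S)$ is
determined by its degree. So $\theta$ and the evaluation agree in $P_1(S)$. The
obstruction to lifting a homotopy between them from $P_{m-1}(S)$ to $P_m(S)$
lies in $[\Sigma^\infty\Sigma^2\Omega^2S,D_m]$. Since
$\Omega^2S=\Omega J(T\wedge S^2)$, the family $\Sigma^2\Omega^2S$ has cells
bounded by $2k+1$. For $m=p^j>1$ we have $2m+1<4m-2j-1$ by~\eqref{range}. The
obstruction groups therefore vanish, by \ref{cells} and~\ref{gem}, and the
homotopy lifts to~$S$.
\end{proof}

\section{}\label{sec5}

We turn to the iterated fibers. Applying $(-)^{[m]}$ to \ref{equivariant}, we
see that every family $S^{[m]}$ has a CMN map.

Let $\Gamma_m\subset S(mL)$ be the join of $S((m-1)L)$ with the set of
$p^{\text{th}}$ roots of unity in the last coordinate. It is a free
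$G$-complex, and $\Gamma_m/G$ is the $(2m-2)$-skeleton of~$BG$. Thus
$B_m=(\Gamma_{m+}\wedge S^L)/G$. Collapsing $S((m-1)L)$ gives a $G$-map
\[
\tilde c\colon\Gamma_{m+}\wedge S^L\to G_+\wedge S^{2m}
\]
which induces $c$ on orbit spaces.

\begin{lemma}\label{formula}
Let $Y$ be a family with a CMN map, and let
$\sigma\colon Y\to\Omega^{2m}\sh Y$. Suppose that the composition
\[
\Gamma_{m+}\wedge S^L\wedge Y\to S^L\wedge Y\xrightarrow{e}\sh_LY
\]
is $G$-homotopic to $\tilde c\wedge1$ followed by the $G$-map
$G_+\wedge S^{2m}\wedge Y\to\sh_LY$ which extends the adjoint of~$\sigma$. Then
\[
t_m^*\sim c^*\circ\Omega^{2m}\pi\circ\Omega^2\sigma\colon
\Omega^2Y\to\Map(B_m,Y).
\]
\end{lemma}

\begin{proof}
Consider the $G$-map
\[
\Gamma_{m+}\wedge S^L\wedge\Omega^2Y\to S^L\wedge\Omega^2Y
\xrightarrow{e}\Omega^2\sh_LY\xrightarrow{\psi}Y .
\]
Since $G$ acts freely on $\Gamma_m$ and trivially on~$Y$, this is the same as a
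map $B_m\wedge\Omega^2Y\to Y$. By~\ref{cmn} its adjoint is~$t_m^*$. By the
hypothesis its adjoint is $c^*\circ\Omega^{2m}\pi\circ\Omega^2\sigma$.
\end{proof}

\begin{Theorem}\label{factor}
For all $m\geq1$ and $n\geq2$, the maps
$\pi\colon\Omega^2F_m(S^{2n+1})\to F_m(S^{2n-1})$ commute with $\sigma_m$ up to
homotopy, and
\[
t_m^*\sim c^*\circ\Omega^{2m}\pi\circ\Omega^2\sigma_m\colon
\Omega^2F_m(S^{2n-1})\to\Map(B_m,F_m(S^{2n-1})).
\]
\end{Theorem}

\begin{proof}
Let $Y=S^{[m]}$. By \eqref{sigmaU}, $e$ is the composition
\[
S^L\wedge Y\to S^{(m-1)L}\wedge S^L\wedge Y\to\sh_LY,
\]
where the first map is induced by $S^0\subset S^{(m-1)L}$ and the second is an
equivariant map adjoint to~$\sigma_m$. Regard $S^{(m-1)L}$ as the unit disc
modulo its boundary. The formula
\begin{equation}\label{homotopy}
(w,z)\mapsto sw,\qquad(w,z)\in S((m-1)L\oplus L),\quad0\leq s\leq1,
\end{equation}
is an equivariant homotopy of maps $S(mL)\to S^{(m-1)L}$ which starts at the
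constant map to~$0$. At $s=1$ it collapses $S((m-1)L)$ and has degree one on
each top cell of~$\Gamma_m$. This verifies the hypothesis of~\ref{formula} with
$\sigma=\sigma_m$. Evaluating at $V=\C^{n-2}$ gives the formula.

The map $\pi$ is induced by a map of families $\Omega^2\sh S\to S$, and
$\sigma_m$ is natural for such maps. Hence the two maps $\sigma_m\pi$ and
$\sh(\Omega^{2m}\pi\circ\Omega^2\sigma_m)$ from $\Omega^2\sh Y$ to
$\Omega^{2m}\sh Y$ differ only by an even permutation of loop coordinates and
by the interchange of the two coordinates in $\sh_{\C^2}Y$. Since $U(2)$ is
connected, they are homotopic.
\end{proof}

\begin{Theorem}\label{null}
If $l>m$ and $n\geq2$, the map
$t_m^*\colon\Omega^2F_l(S^{2n-1})\to\Map(B_m,F_l(S^{2n-1}))$ is null homotopic.
\end{Theorem}

\begin{proof}
Apply \ref{factor} with $l$ in place of~$m$, and restrict to the skeleton
$B_m\subset B_l$. There $t_l$ restricts to $t_m$ and $c$ is constant.
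\end{proof}

Let $\iota\colon S^2\to M_m$ be the inclusion into the mapping cone of~$t_m$.

\begin{lemma}\label{section}
Let $F=F_l(S^{2n-1})$ with $l>m$ and $n\geq2$. For each complex $K$ and each
$r\geq1$, the restriction
$\Map(K\wedge M_m^r,F)\to\Map(K\wedge S^{2r},F)$ has a right homotopy inverse.
\end{lemma}

\begin{proof}
By~\ref{null}, the restriction $\Map(M_m,F)\to\Omega^2F$ has a right homotopy
inverse. Apply the functors $\Map(K\wedge M_m^i\wedge S^{2(r-1-i)},-)$ for
$0\leq i<r$, and compose.
\end{proof}

\begin{lemma}\label{morava}
If $m=p^k$ with $k\geq1$, then $\iota\colon S^2\to M_m$ is zero in the Morava
$K$-theory $K(k)_*$.
\end{lemma}

\begin{proof}
The formula $z\mapsto z^p$ defines a map $S^L\to S^{L^{\otimes p}}$ which is
equivariant for the circle group. Over $\C P^\infty$ it pulls the Thom class
back to a power series $h(x)$ times the Thom class. Restricting to the zero
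section gives $xh(x)=[p](x)=v_kx^{p^k}$. Over $BG$ the bundle $L^{\otimes p}$
is trivial, so $t_m^*$ takes the generator of $K(k)^*(S^2)$ to $v_kx^{m-1}$
times the Thom class. Since $\Gamma_m/G$ has dimension $2p^k-2$, its
Atiyah--Hirzebruch spectral sequence collapses, and $x^{m-1}\neq0$. Thus $t_m$
is nonzero in $K(k)^*$, and hence onto in~$K(k)_*$.
\end{proof}

\begin{corollary}\label{vk}
Let $v\colon\Sigma^dK\to K$ be a $v_k$ self map of a finite complex, $k\geq1$.
There are integers $a$ and $r$, depending only on~$v$, such that $v^r$ induces
a null homotopic map
\[
\Map(\Sigma^aK,F_l(S^{2n-1}))\to\Map(\Sigma^{a+rd}K,F_l(S^{2n-1}))
\]
for all $l>p^k$ and all $n\geq2$.
\end{corollary}

\begin{proof}
After replacing $v$ by an iterate, it is zero in $K(h)_*$ for all $h\neq k$,
$0\leq h\leq\infty$. Regard it as a stable map $S^d\to R$, where $R$ is the
endomorphism ring spectrum of~$K$. Let $m=p^k$. By~\ref{morava}, the map
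$v\wedge\iota\colon S^{d+2}\to R\wedge M_m$ is zero in every $K(h)_*$. By the
nilpotence theorem \cite[Theorem~3]{HS}, a map of finite spectra with this
property has a null smash power, say the~$r^{\text{th}}$. Multiplying in~$R$,
we find that
\[
v^r\wedge\iota^{\wedge r}\colon\Sigma^{rd}K\wedge S^{2r}\to K\wedge M_m^r
\]
is null homotopic after finitely many suspensions. Now apply~\ref{section}.
\end{proof}

Note: The condition $l>p^k$ cannot be weakened to $l\geq p^k$. By~\cite{A1},
the $v_k$-periodic homotopy of $F_{p^k}(S^{2n-1})$ is that of a finite spectrum
of type~$k$.

\section{}\label{sec6}

It remains to make the case of $v_1$ explicit. Let $V(0)=S^0\cup_pe^1$ be the
Moore spectrum, $\delta\colon V(0)\to S^1$ the pinch map, and
$\alpha\colon S^q\to V(0)$ the class with $\delta\alpha=\alpha_1$. Below
dimension $pq-2$, the groups $\pi_*(V(0))$ have a basis consisting of the
classes $v_1^i$ and $v_1^i\alpha_1$. The cofiber of the Adams map
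$v_1\colon\Sigma^qV(0)\to V(0)$ is~$V(1)$. It is the unique spectrum of finite
type whose cohomology is the exterior algebra on the Milnor operations $Q_0$
and $Q_1$~(\cite{To}). Let $M$ be the spectrum $\Sigma^{-2}M_p$.

\begin{lemma}\label{Mp}
$M$ is obtained from $\bigvee_{i=0}^{p-2}\Sigma^{2i}V(0)$ by attaching the cone
on a map $u\,\alpha\delta\colon\Sigma^{q-1}V(0)\to V(0)$, where $u$ is a unit.
\end{lemma}

\begin{proof}
The cells of $M$ form Moore spectra $\Sigma^{2i}V(0)$ for $0\leq i\leq p-1$.
Since $[\Sigma^iV(0),V(0)]=0$ for $0<i<q-2$, the only possible attaching map is
from the last of these to the first. Its restriction to the bottom cell is a
multiple of $\alpha_1$ and is detected by $\mathcal P^1$ on $H^2(M_p)$. This
operation is the $p^{\text{th}}$ power, which vanishes because the mapping cone
$M_p$ has category at most two. So the attaching map is a multiple
of~$\alpha\delta$. If it were zero, $V(0)$ would be a retract of~$M$, contrary
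to~\ref{morava}.
\end{proof}

\begin{Theorem}\label{vone}
Let $F=F_l(S^{2n-1})$ with $l>p$ and $n\geq2$. The restriction
$\Map(\Sigma^{4p}V(1),F)\to\Omega^{4p}F$ has a right homotopy inverse, and
$v_1^2$ annihilates $\pi_*(F;\Z/p)$.
\end{Theorem}

\begin{proof}
By~\ref{Mp}, $\alpha\delta$ is null in~$M$, so the image of $\alpha$ in
$\pi_q(M)$ is divisible by~$p$. Since $p\iota=0$, we get $\alpha\wedge\iota=0$
in $\pi_q(M\wedge M)$. Hence the bottom cell of $M\wedge M$ extends over
$N=V(0)\cup_\alpha e^{q+1}$. The summand of $N\wedge N$ fixed by the
transposition has cells in dimensions $0$, $1$, $q+1$ and $q+2$, and its
cohomology is the exterior algebra on $Q_0$ and~$Q_1$. So it is~$V(1)$, and we
obtain a map $V(1)\to M^4$ of degree one on the bottom cell. By the Freudenthal
theorem it is realized by a map of spaces after $4p$ suspensions. The first
statement now follows from~\ref{section}.

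We have $\pi_i(V(1))=0$ for $2q-1\leq i\leq2q+1$. Therefore the composition
\[
\Sigma^{2q}V(0)\xrightarrow{v_1^2}V(0)\to V(0)\wedge V(1)
\]
is null, and it is null as a map of spaces after $4p$ suspensions. By the first
statement, every map $\Sigma^iV(0)\to F$ with $i\geq4p$ extends over
$\Sigma^iV(0)\wedge V(1)$, and so is killed by~$v_1^2$. There are no essential
maps with $i<4p$, since $F$ is $(4p^2-5)$-connective by \ref{conn}, \ref{AM}
and \ref{gem}(a).
\end{proof}

Finally we replace $F_p(S^{2n-1})$ by $W_n$ itself. Let $W=S^{[2]}$, so that
$W_n=W(\C^{n-2})$.

\begin{Theorem}\label{secondary}
There is a map of families $\sigma\colon W\to\Omega^{2p}\sh W$ with
\[
t_p^*\sim c^*\circ\Omega^{2p}\pi\circ\Omega^2\sigma .
\]
For each $n\geq2$, the map $\sigma\colon W_n\to\Omega^{2p}W_{n+1}$ induces an
isomorphism in~$\pi_{2np-3}$. For every $x\in\pi_*(W_n)$, the class
$\pi_*\sigma_*(x)$ lies in $\{x,p,\alpha_1\}$, up to a fixed unit.
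\end{Theorem}

\begin{proof}
We first show that
\begin{equation}\label{vanish}
[\Sigma^iW,\sh W]=0\qquad\text{for }0\leq i\leq2p-2 .
\end{equation}
The family $W$ fibers over the suspension $S$ with fiber
$Y=\Omega^2J(T\wedge S^4)$. The clutching construction gives a cofibration
$Y\to W\to S\wedge Y_+$. By \ref{cells}(b), $W$ has cells bounded by
$\max(3,4k-2)$. On the other hand, $\sh W$ is the limit of a tower whose layers
are the $\sh D_m^{[2]}$ with $m=p^j$, $j\geq1$. Such a layer has degree at
most~$m$, and $(\sh D_m^{[2]})^{[k]}(0)$ is $(6m-2j-1)$-connective for
$k\leq m$, by \ref{AM}(b) and~\ref{conn}. Since $4m-2+i<6m-2j-1$,
\eqref{vanish} follows from \ref{cells}(a).

Now consider the map $S(pL)_+\wedge S^L\wedge W\to\sh_LW$ given by~$e$. It is
equivariant for the circle group. The sphere $S((p-1)L)$ is built from free
cells $S^1\times D^{2i}$ with $i\leq p-2$. By \eqref{vanish}, the map is
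equivariantly null homotopic over this sphere. Hence it factors through
$S^1_+\wedge S^{2p}\wedge W$, and the resulting map $S^{2p}\wedge W\to\sh W$
has an adjoint~$\sigma$. Restricting to $G$ and to $\Gamma_p$ gives the
hypothesis of~\ref{formula}. This proves the formula.

Put $b=2np-3$. By \ref{conn}, \ref{AM} and \ref{gem}(a), the space
$F_k(S^{2n+1})$ is $(b+2p)$-connective for $k\geq2$, and $F_{p+1}(S^{2n-1})$ is
$(2np^2-5)$-connective. It follows from \eqref{weiss} that both
$F_p(S^{2n-1})\to W_n$ and $\sigma_p$ induce isomorphisms in~$\pi_b$. Let
$y\colon S^b\to F_p(S^{2n-1})$. The equivariant map
\[
S((p-1)L)_+\wedge S^L\wedge S^b\to W(L\oplus\C^{n-2})
\]
determined by $y$ has two null homotopies: the one chosen above, and the one
given by~\eqref{homotopy}. They are homotopic, because
$\pi_{b+3+2i}(W_{n+1})=0$ for $i\leq p-2$. Hence $\sigma$ and $\sigma_p$
correspond in~$\pi_b$, and $\sigma$ induces an isomorphism there.

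Lastly let $x\in\pi_i(W_n)$ and put $y=\pi_*\sigma_*(x)\in\pi_{i+q}(W_n)$. We
may assume that $i\geq4p-3$, so that the complexes below are in the stable
range. The formula says that $x\circ\Sigma^{i-2}t_p\sim y\circ\Sigma^{i-2}c$.
Thus $(x,y)$ extends over the mapping cone of
\[
(t_p,-c)\colon\Sigma^{i-2}B_p\to S^i\vee S^{i+q}.
\]
Let $\bar x$ be the restriction of this extension to $\Sigma^iV(0)$.
By~\ref{Mp}, the top Moore space of the mapping cone is attached by
$(u\,\alpha\delta,\pm\delta)$. So $(u\,\bar x\alpha\pm y)\delta=0$, and
$u\,\bar x\alpha\pm y$ is divisible by~$p$. But $p$ annihilates $\pi_*(W_n)$,
by~\ref{null} with $m=1$. Hence $y=\mp u\,\bar x\alpha$, and $\bar x\alpha$
represents the Toda bracket up to sign.
\end{proof}

The last theorem has the following place in the program of~\cite{G2}. Since
$\pi\colon\Omega^2S^{2n+1}\to S^{2n-1}$ is part of a map of families, its fiber
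has a double suspension. The fiber of that double suspension is the fiber of
$\pi\colon\Omega^2W_{n+1}\to W_n$. This map therefore plays the role of the
first differential in the EHP sequence for the Moore spectrum, and
\ref{secondary} shows that it is a factor of~$v_1$. In the same way
\ref{factor} shows that $\pi$ is a factor of $v_k$ on $F_{p^k}$ for every~$k$.

We have not identified the fiber of our map $\pi$ with the loop space of an
Anick space, and we have not constructed the EHP sequences for the individual
complexes $V(k)$, $k\geq1$, which are envisaged in~\cite{G2}. Nor does the
argument extend as it stands to $p=3$, where \eqref{range} fails for $m=3$. It
would be interesting to know the correct form of \ref{null} at the primes $2$
and~$3$.

\end{document}
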